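\documentclass{amsart}
\usepackage{amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\secref}[1]{\S\,\ref{#1}}
\newcommand{\pN}{\mathsf{N}}
\newcommand{\pE}{\mathsf{E}}
\newcommand{\pS}{\mathsf{S}}
\newcommand{\pW}{\mathsf{W}}
\newcommand{\tile}[1]{\begin{tikzpicture}[baseline=-3pt,scale=0.9]
\draw[dotted] (-0.5,-0.5) rectangle (0.5,0.5);
\begin{scope}[very thick,blue] #1 \end{scope}\end{tikzpicture}}

\title[The growth constant of the Bl\"ote--Nienhuis theta polymer]
{Non-local currents and the growth constant of the Bl\"ote--Nienhuis theta polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vertex-interacting self-avoiding walk is a polymer on the square lattice with a bending energy and a short-range attraction. Bl\"ote and Nienhuis found an integrable point of this model, regarded as a collapse point, at which the growth constant is predicted to be $2\cos\frac{\pi}{16}+\sqrt2\sin\frac{\pi}{16}$. We prove this prediction. The conservation law of a non-local $U_q(A_2^{(2)})$ current is applied twice: in a half-plane, and on a branched surface made of fourteen quadrants. Attraction destroys the submultiplicativity on which earlier proofs rely. We replace it by a reflection argument, which also shows that the free energies of walks and polygons exist and coincide for every strength of the attraction.
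\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Few lattice polymers have a growth constant that is known exactly. For the self-avoiding walk on the honeycomb lattice, Nienhuis~\cite{Nie82} predicted the value $\sqrt{2+\sqrt2}$. Duminil-Copin and Smirnov~\cite{DCS12} proved it by means of an observable that obeys a linear relation around each vertex. Ikhlef and Cardy~\cite{IC09} found such observables in the integrable ${\rm O}(n)$ model on the square lattice. Their origin was explained by Ikhlef, Weston, Wheeler and Zinn-Justin~\cite{IWWZ13}: they are non-local currents, in the sense of Bernard and Felder~\cite{BF91}, of the algebra $U_q(A_2^{(2)})$, and the linear relation is a conservation law. Glazman~\cite{Gla15} used this relation to determine the growth constant of a weighted walk on $\mathbb Z^2$ (see also~\cite{GM20}). In these theorems on growth constants, the polymer repels itself.

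The square-lattice model has another integrable point with positive weights, at which the polymer strongly attracts itself. A \emph{vertex-interacting self-avoiding walk} is a path on $\mathbb Z^2$ that uses no edge twice and may touch itself at a vertex, but may not cross itself. Give it a weight $p$ for each vertex where it goes straight and a weight $\tau$ for each vertex that it visits twice. Let $c_N$ be the total weight of walks of length $N$ with a given start, and $p_N$ that of closed walks (polygons) up to translation; our conventions are fixed in \secref{ssec:tiles}. Bl\"ote and Nienhuis~\cite{BN89} identified the point
\begin{equation}\label{eq:BN}
p=\sqrt2\,\sin\frac{\pi}{16}=0.2758\ldots,\qquad
\tau=\sqrt2\,\mu\cos\frac{3\pi}{16}=2.6309\ldots,
\end{equation}
and their solution predicts that the growth constant there is
\begin{equation}\label{eq:mu}
\mu=2\cos\frac{\pi}{16}+\sqrt2\,\sin\frac{\pi}{16}=2.2374\ldots
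\end{equation}
This point, called $\Theta_{\rm BN}$, is one of the standard candidates for a solvable collapse transition in two dimensions. It has been studied by the Bethe ansatz~\cite{WBN92,VJS15} and numerically~\cite{FP03,BOP13}. To our knowledge the value \eqref{eq:mu} has not been proved.

The difficulty is that $\tau>1$. When a walk is cut into pieces, the rewards for contacts between the pieces are lost, so the whole weighs more than the product of its parts. This invalidates both halves of the argument of~\cite{DCS12,Gla15}: the Hammersley--Welsh decomposition~\cite{HW62} into bridges, and the bound of an arch by two bridges. Even the existence of $\lim c_N^{1/N}$ is no longer clear. This is a familiar obstacle for self-attracting walks~\cite{TJOW96}; for related models it has been overcome for special step distributions~\cite{Uel02} and for weak attraction~\cite{HH19}. We prove the following.

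\begin{theorem}\label{thm:BN}
At the point \eqref{eq:BN},
\[
\lim_{N\to\infty}c_N^{1/N}=\lim_{N\to\infty}p_{2N}^{1/2N}=2\cos\frac{\pi}{16}+\sqrt2\,\sin\frac{\pi}{16}\,.
\]
Moreover $\sum_N p_N\mu^{-N}<\infty$, and $c_N\le\mu^N\exp(CN^{2/3}\log N)$ for a constant $C$ and all $N\ge2$.
\end{theorem}

\begin{theorem}\label{thm:free}
For all $p,\tau>0$, the limits $\lim c_N^{1/N}$ and $\lim p_{2N}^{1/2N}$ exist and are equal. The same holds if the walk may also cross itself at a vertex, with any non-negative weight per crossing.
\end{theorem}

The second statement includes the interacting self-avoiding trail at every temperature.

Our starting point is the view taken in~\cite{IWWZ13}, that the linear relation is the local conservation of a current. Such a law holds on any flat disc made of tiles, whether or not the disc embeds in the plane. In a half-plane it bounds the polygons from above. On a surface that winds three and a half times around a point, the flux through the two sides of the surface is purely imaginary, and the real part of the flux has to escape to infinity. This gives a lower bound without cutting any walk. The use of a covering surface is borrowed from Duminil-Copin's work on the random-cluster model~\cite{DC12}. The two bounds concern different objects. We link them by filling a large square with reflected copies of a small block and merging the resulting loops at their contacts. The reflections are in the spirit of chessboard estimates~\cite{FILS78}, and loops in neighbouring boxes are merged, for a different purpose, in~\cite{DKY14}.

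In \secref{sec:model} we describe the model in terms of tiles and collect some elementary facts about polygons. The current is constructed in \secref{sec:current}, where we also derive the two bounds. In \secref{sec:compare} we compare open walks with polygons, for arbitrary weights. The theorems are deduced in \secref{sec:growth}, and \secref{sec:conclusion} lists what remains open.

\section{Walks, polygons and tiles}
\label{sec:model}

\subsection{The tile model}
\label{ssec:tiles}
We represent each vertex of the lattice by a unit square, or \emph{tile}, with corners in $\mathbb Z^2$. The midpoints of its sides are its \emph{ports}, denoted $\pN,\pE,\pS,\pW$. A \emph{step} joins two ports of one tile, and is drawn as a segment or a quarter circle. Up to rotation, the states of a tile and their weights are
\begin{center}
\begin{tabular}{ccccc}
\tile{} &
\tile{\draw (0,0.5) arc (180:270:0.5);} &
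\tile{\draw (0,-0.5) -- (0,0.5);} &
\tile{\draw (0,0.5) arc (180:270:0.5); \draw (0,-0.5) arc (0:90:0.5);} &
\tile{\draw (0,-0.5) -- (0,0.5); \draw (-0.5,0) -- (0.5,0);} \\[5mm]
$1$ & $u$ & $v$ & $w$ & $c$
\end{tabular}
\end{center}
with $u,v,w>0$ and $c\ge0$. The weight $\omega$ of a configuration is the product of the weights of its tiles.

A \emph{walk} of length $N$ is a sequence of distinct ports $e_0,\dots,e_N$ joined by steps, with consecutive steps in different tiles. A \emph{loop} is a closed sequence of this kind, with no starting point or orientation. A \emph{polygon} is a loop up to translation. Let $Z_N$ be the total weight of walks of length $N$ in the plane with a given initial port and first tile. Let $P_N$ be the total weight of polygons of length $N$, and put
\[
G=\sum_N P_N\in(0,\infty]\,.
\]
The quantities $c_N$ and $p_N$ of the introduction are $Z_N$ and $P_N$ for $(u,v,w,c)=(1,p,\tau,0)$. The substitution
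\begin{equation}\label{eq:scale}
(u,v,w,c)\mapsto(\kappa u,\kappa v,\kappa^2w,\kappa^2c)
\end{equation}
multiplies the weight of every walk or polygon of length $N$ by $\kappa^N$.

\subsection{Polygons}
\label{ssec:polygons}
The \emph{root} of a loop is the leftmost tile that it visits in its lowest row. The root contains a single step, the turn $\pN\pE$. Likewise the rightmost tile in the highest row contains only the turn $\pS\pW$.

\begin{lemma}\label{lem:polygons}
The limit $\mu_P=\lim P_{2N}^{1/2N}$ exists in $(0,\infty)$, and $\liminf Z_N^{1/N}\ge\mu_P$.
\end{lemma}

\begin{proof}
Take polygons of lengths $N$ and $M$. Place the root of the second on the rightmost tile of the highest row of the first. They share only this tile, which now holds two turns. Replacing its state by the other state with two turns gives one polygon of length $N+M$. If the tiles are ordered by row and then by column, the modified tile is the first at which the cumulative number of steps exceeds $N$. So the construction is injective, and
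\[
P_{N+M}\ge \frac{w}{u^2}\,P_NP_M\,.
\]
We have $P_N=0$ for odd $N$, while $P_N>0$ for even $N\ge4$, and $P_N$ grows at most exponentially. Fekete's lemma gives the limit.

Deleting the step in the root turns a polygon into a walk that starts at the port $\pN$ of the root and ends at its port $\pE$. Hence $Z_{N-1}\ge P_N/u$. Deleting the last step of this walk as well is again injective, since its final port is known, and it divides the weight by at most $\max(u,v,w/u,c/v)$. Thus $Z_{N-2}$ is also at least a constant times $P_N$.
\end{proof}

\subsection{Flat domains and the fan}
\label{ssec:fan}
A \emph{flat domain} is a closed disc obtained by gluing finitely many tiles along their sides, by translations, with four tiles around every interior corner. Walks in it are defined as above. By the Gauss--Bonnet formula, a simple closed curve in a flat domain turns by $2\pi$ if the region it encloses is on its left, and by $-2\pi$ otherwise.

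Apart from rectangles we need only one example. For $1\le j\le14$, let $Q_j$ be a copy of the first quadrant rotated by $(j-1)\pi/2$. For $j\le 13$, glue $Q_j$ to $Q_{j+1}$ along their common half-axis. We call the resulting surface $\Sigma$ the \emph{fan}. It has an apex of angle $7\pi$, and it is bounded by an \emph{initial ray} in $Q_1$ and a \emph{final ray} in $Q_{14}$. It projects to the plane, the apex going to the origin. The fourteen $R\times R$ squares at the apex form a flat domain $\Sigma_R$.

Walks in $\Sigma$ will always start at the port of the initial ray that is next to the apex. We write $Z_N^\Sigma$ for the total weight of those of length $N$.

\section{The non-local current and its conservation law}
\label{sec:current}

Throughout this section $c=0$, so that every walk of non-zero weight is a simple arc. We put
\begin{equation}\label{eq:weights}
\psi=\frac{\pi}{16},\qquad \zeta=e^{i\psi},\qquad
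u=\frac1\mu,\qquad v=\sqrt2\,u\sin\psi,\qquad w=\sqrt2\,u\cos3\psi\,.
\end{equation}
These are the weights $(1,p,\tau,0)$ of \eqref{eq:BN}, rescaled by \eqref{eq:scale} with $\kappa=1/\mu$.

\subsection{Conservation in the bulk}
\label{ssec:bulk}
Let $D$ be a flat domain and $e_0$ a port on its boundary. For a walk $\gamma$ from $e_0$, let $T(\gamma)$ be the number of its left turns minus the number of its right turns. The walk carries a current $\omega(\gamma)\zeta^{T(\gamma)}$ through its last port, in its direction of travel. The walk of length zero carries a unit current into $D$.

\begin{proposition}\label{prop:conserv}
The total current into each tile equals the total current out of it. Consequently
\begin{equation}\label{eq:flux}
\sum_{\gamma:\,e_0\to\partial D}\omega(\gamma)\,\zeta^{T(\gamma)}=1\,,
\end{equation}
where the sum is over walks of positive length that end on the boundary.
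\end{proposition}

\begin{proof}
Fix a tile $t$. A walk ending at a port of $t$ is \emph{outgoing} if its last step lies in $t$, and \emph{incoming} otherwise. Every outgoing walk extends a unique incoming walk by one step. An incoming walk has at most one step in $t$. By rotation we may assume that it first reaches $t$ at the port $\pS$.

If it has no step in $t$, it has three extensions, and the current is conserved provided
\begin{equation}\label{eq:loc1}
v+u\zeta+u\zeta^{-1}=1\,.
\end{equation}

Otherwise it leaves $t$ through a port $a$ and returns through a port $b$. We pair it with the walk that goes from $\pS$ to $b$ and then traverses the same outer arc backwards, ending at $a$. The two walks have the same initial part and the same states in all other tiles, and we factor out these common contributions. Closing the outer arc by the step $ab$ gives a simple closed curve. The port $\pS$ lies outside this curve, because the initial part of the walk joins it to $\partial D$ without meeting the curve. This determines the turning of the outer arc.

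Suppose that $\{a,b\}=\{\pE,\pW\}$. The arc from $\pE$ to $\pW$ has $T=4$. The two incoming walks contribute $u\zeta^{3}$ and $u\zeta^{-3}$, and their extensions to $\pN$ contribute $w\zeta^4$ and $w\zeta^{-4}$. We need
\begin{equation}\label{eq:loc2}
u\cos3\psi=w\cos4\psi\,.
\end{equation}

Suppose that $\{a,b\}=\{\pE,\pN\}$. The arc from $\pE$ to $\pN$ has $T=3$. The walk that leaves through $\pE$ contributes $u\zeta^2$, and its extension to $\pW$ contributes $w\zeta$. The walk that leaves through $\pN$ contributes $v\zeta^{-3}$, and its only extension is a crossing, of weight zero. We need
\begin{equation}\label{eq:loc3}
u\zeta^2+v\zeta^{-3}=w\zeta\,.
\end{equation}
The remaining case $\{a,b\}=\{\pW,\pN\}$ gives the complex conjugate of \eqref{eq:loc3}.

Dividing \eqref{eq:loc3} by $\zeta$ and separating real and imaginary parts, we see that it is equivalent to
\[
v=u\,\frac{\sin\psi}{\sin4\psi}\,,\qquad w=u\,\frac{\sin5\psi}{\sin4\psi}\,.
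\]
Since $\sin4\psi=\cos4\psi=1/\sqrt2$ and $\sin5\psi=\cos3\psi$, the weights \eqref{eq:weights} satisfy these two relations and \eqref{eq:loc2}. Equation \eqref{eq:loc1} then reads $u(2\cos\psi+\sqrt2\sin\psi)=1$, which is \eqref{eq:mu}.

Finally, sum over all tiles. A walk ending at an interior port is outgoing for one tile and incoming for the next, so it cancels. What remains is \eqref{eq:flux}.
\end{proof}

{\em Remark:} Proposition~\ref{prop:conserv} is the relation of~\cite{IC09}, in the form of a conservation law given to it in~\cite[\S 4.2.1]{IWWZ13}. We have included its proof because we need it on surfaces that are not planar. The weights \eqref{eq:weights} are obtained from the solution of the $U_q(A_2^{(2)})$ intertwining relations in~\cite[\S 3.4]{IWWZ13} by setting $q=\zeta^2$ and $x=\zeta$ and dividing by the weight of the empty tile. The only difference is the sign of one type of turn, which is a gauge choice. The loop weight $-(q^4+q^{-4})$ then vanishes. Equations \eqref{eq:loc1}--\eqref{eq:loc3} also have a positive solution for $\psi=3\pi/16$. That is the repulsive model of~\cite{Gla15}.

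\subsection{Application to the half-plane}
\label{ssec:half}

\begin{proposition}\label{prop:half}
For the weights \eqref{eq:weights}, $G\le(u/v)^2/\cos\frac{\pi}{8}$.
\end{proposition}

\begin{proof}
Let $D$ be a rectangle with $e_0$ on its bottom side. A walk ending on the top side has $T=0$, one ending on a vertical side has $T=\pm1$, and one ending on the bottom side has $T=\pm2$. So every term of \eqref{eq:flux} has non-negative real part. Letting $D$ increase to a half-plane, we find that the walks which return to the boundary line have total weight at most $1/\cos\frac{\pi}{8}$.

Now place a polygon in this half-plane with $e_0$ as the port $\pS$ of its root. The tile to the right of the root lies in the lowest row, so it holds a single step, $\pW\pE$ or $\pW\pN$. Replace the step $\pN\pE$ in the root by $\pN\pS$. In the next tile, replace $\pW\pE$ by $\pS\pE$, or $\pW\pN$ by $\pS\pN$. This maps polygons injectively to walks from $e_0$ that return to the boundary line. The weight is multiplied by $1$ or by $(v/u)^2$, and $v<u$.
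\end{proof}

\subsection{Application to the fan}
\label{ssec:escape}

\begin{proposition}\label{prop:fan}
For the weights \eqref{eq:weights} and every $R\ge1$,
\[
\sum_{N\ge R}Z_N^\Sigma\ \ge\ \cos\frac{3\pi}{8}\,.
\]
\end{proposition}

\begin{proof}
We apply \eqref{eq:flux} in $\Sigma_R$, and count angles in units of $\pi/2$. A walk ending on the initial ray has $T=-2$, as in the half-plane. Close up a walk ending on the final ray by following the boundary through the apex back to $e_0$. The closed curve turns by $+1$ at each end of the walk and by $2-14=-12$ at the apex. Its total turning is $4$, so $T=14$.

Multiply \eqref{eq:flux} by $\zeta^{-6}$ and take real parts. The walks ending on the two rays now have phases $\zeta^{\mp8}=\mp i$, and drop out. The right-hand side becomes $\cos6\psi=\cos\frac{3\pi}{8}$. Each remaining walk ends on an outer side of one of the fourteen squares, so it has length at least $R$, and it contributes at most its weight.
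\end{proof}

\section{From polygons to open walks}
\label{sec:compare}

In this section the weights $u,v,w>0$ and $c\ge0$ are arbitrary, and we assume only that $G<\infty$. We put $\lambda=1+c/w$. The aim is to bound the weight of several strands together, including all contacts between them, at a cost that depends on the number of strands and hardly at all on their length.

\subsection{Merging loops}
\label{ssec:merge}

\begin{lemma}\label{lem:merge}
Consider a square of $A$ tiles in the plane. For $0<s\le1$, the configurations in it that consist of at most $\ell$ loops, and of nothing else, have total weight at most
\[
s^{-2\ell}\exp\big(s(\lambda+G)A\big)\,.
\]
\end{lemma}

\begin{proof}
As long as two different loops share a tile, choose such a tile by a fixed rule and change its state to a different state with two turns. This merges the two loops. Both steps of the tile then belong to one loop, so no tile is changed twice, and at most $\ell$ tiles are changed in all.

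Fix the final configuration and the set of changed tiles, and let $j$ be the size of this set. Each changed tile was originally a crossing or the other state with two turns. So the original configurations that lead to these data have total weight at most $\lambda^j$ times the final weight.

In the final configuration no two loops share a tile. Its weight is therefore the product of the weights of its loops. Each loop is specified by a polygon and the position of its root, and the roots are distinct. The total weight is thus at most
\[
\Bigg(\sum_{j\le\ell}\binom Aj\lambda^j\Bigg)\Bigg(\sum_{j\le\ell}\binom AjG^j\Bigg).
\]
It remains to use $\sum_{j\le\ell}\binom Aj y^j\le s^{-\ell}(1+sy)^A\le s^{-\ell}e^{syA}$ for $y=\lambda$ and $y=G$.
\end{proof}

\subsection{Reflecting a block}
\label{ssec:reflect}
Let $S$ be a set of boundary ports of a square of $r\times r$ tiles. Let $Y(S)$ be the total weight of the configurations in this square that consist of open arcs, with no loops, and whose set of endpoints is exactly $S$.

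\begin{lemma}\label{lem:block}
$Y(S)\le e^{\lambda+G}\,r^{2|S|}$.
\end{lemma}

\begin{proof}
Arrange $M^2$ such squares in an $M\times M$ array, and choose a configuration counted by $Y(S)$ independently for each. Reflect it from left to right if its column in the array is odd, and from top to bottom if its row is odd. Reflections preserve weights, and the endpoints now match across every interior side of the array. The total weight of all choices is $Y(S)^{M^2}$.

An even number of endpoints is left on the boundary of the array. Surround the array by a ring of $4Mr+4$ tiles. Pair the endpoints consecutively in cyclic order, and join each pair by a path in the ring. Each tile of the ring borders at most one port of the array, so it receives at most one step. The ring is filled in the same way for all choices, and its weight is at least $\delta^{4Mr+4}$, where $\delta=\min(1,u,v)$.

We have obtained, injectively, configurations of loops in a square of $(Mr+2)^2$ tiles. Every loop contains one of the $M^2|S|/2$ original arcs. Lemma~\ref{lem:merge} with $s=r^{-2}$ gives
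\[
Y(S)^{M^2}\,\delta^{4Mr+4}\le r^{2M^2|S|}\exp\Big((\lambda+G)\frac{(Mr+2)^2}{r^2}\Big).
\]
Take the $M^2$-th root and let $M\to\infty$.
\end{proof}

\subsection{Cutting a walk into blocks}
\label{ssec:cut}

\begin{proposition}\label{prop:compare}
If $G<\infty$, there is a constant $C$, depending on the weights, such that for all $N\ge2$
\[
\max\big(Z_N,\,Z_N^\Sigma\big)\le\exp\big(CN^{2/3}\log N\big)\,.
\]
\end{proposition}

\begin{proof}
We treat the fan. The argument in the plane is the same, without an apex.

Let $r\ge1$ and $a\in\{0,\dots,r-1\}$. Consider the grid formed by the horizontal and vertical lines of the plane whose constant coordinate is congruent to $a$ modulo $r$. Cut $\Sigma$ along the preimage of this grid, and call the pieces \emph{blocks}.

If a square of the grid does not contain the origin in its interior, every block above it projects injectively into it. Lemma~\ref{lem:block} therefore applies to these blocks. If a square does contain the origin in its interior, there is a single block above it, and this block contains the first tile of every walk. In all cases a block has at most $14r^2$ tiles, and at most $28r$ of its ports lie on the cuts.

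Given a walk $e_0,\dots,e_N$, call $e_i$ a \emph{transit port} if $0<i<N$ and $e_i$ lies on a cut. Each port lies on a cut for exactly one value of $a$. So for some $a$ the walk has $k\le N/r$ transit ports. Fix $a$ and $k$. Each transit port lies on the boundary of the block entered at the previous one, or on that of the first block. Hence there are at most $(28r)^k$ possible sequences of transit ports.

Fix such a sequence. It determines the blocks that the walk visits, and in particular the first and the last of them. The walk is determined by the states of the tiles in the visited blocks. In the first and last blocks we sum over all states, which gives a factor at most $B^{28r^2}$, where $B=1+4u+2v+2w+c$.

There are at most $k$ other visited blocks. In each such block $b$, the walk is a family of open arcs whose set of endpoints $S_b$ is prescribed by the sequence, and $\sum_b|S_b|\le2k$. By Lemma~\ref{lem:block}, these blocks contribute a factor at most $e^{(\lambda+G)k}r^{4k}$. No contact has been neglected, since every tile belongs to exactly one block.

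Summing over $a$, $k$ and the sequence, we obtain
\[
Z_N^\Sigma\le r(N+1)\,B^{28r^2}\,\big(28\,e^{\lambda+G}\,r^5\big)^{N/r}\,.
\]
The choice $r=\lceil N^{1/3}\rceil$ proves the claim.
\end{proof}

\section{The growth constant}
\label{sec:growth}

\subsection{General weights: proof of Theorem~\ref{thm:free}}
Take any $u,v,w>0$ and $c\ge0$, and let $0<\kappa<1/\mu_P$. After the substitution \eqref{eq:scale} the series $G$ converges. Proposition~\ref{prop:compare} then shows that $\kappa^NZ_N$ and $\kappa^NZ_N^\Sigma$ grow subexponentially. Letting $\kappa$ increase to $1/\mu_P$, we get
\begin{equation}\label{eq:limsup}
\limsup_{N\to\infty}Z_N^{1/N}\le\mu_P\,,\qquad
\limsup_{N\to\infty}\big(Z_N^\Sigma\big)^{1/N}\le\mu_P\,.
\end{equation}
Together with Lemma~\ref{lem:polygons}, the first inequality gives $\lim Z_N^{1/N}=\mu_P$. \qed

\subsection{The integrable point: proof of Theorem~\ref{thm:BN}}
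We now use the weights \eqref{eq:weights}, for which $Z_N=c_N\mu^{-N}$ and $P_N=p_N\mu^{-N}$. Proposition~\ref{prop:half} gives $G<\infty$, and hence $\mu_P\le1$.

If $\mu_P<1$, the series $\sum_N Z_N^\Sigma$ would converge, by the second inequality in \eqref{eq:limsup}. Its tails would tend to zero, which contradicts Proposition~\ref{prop:fan}. So $\mu_P=1$, and Theorem~\ref{thm:free} gives
\[
\lim_{N\to\infty}c_N^{1/N}=\lim_{N\to\infty}p_{2N}^{1/2N}=\mu\,.
\]
The convergence of $\sum_Np_N\mu^{-N}$ is the statement $G<\infty$. The bound on $c_N$ is Proposition~\ref{prop:compare}. \qed

\section{Conclusions}
\label{sec:conclusion}

We have shown that the conservation of one non-local current fixes the free energy of a strongly self-attracting polymer. Integrability enters only through the flux identity \eqref{eq:flux}. The comparison between walks and polygons, which takes the place of submultiplicativity, holds for all weights.

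Theorem~\ref{thm:BN} determines the growth constant at $\Theta_{\rm BN}$. It does not show that a collapse transition takes place there, and it gives no information on the exponents discussed in~\cite{WBN92,BOP13,VJS15}. The factor $\exp(CN^{2/3}\log N)$ is presumably far from the truth.

Two features of the model were used in \secref{sec:compare}. The weights are invariant under horizontal and vertical reflections, which excludes the anisotropic integrable weights. Two loops in contact can be merged by changing a single tile, so the argument does not apply as it stands to walks with nearest-neighbour attraction. It would also be natural to locate the adsorption transition of this polymer with the boundary conservation laws of~\cite{IWWZ13}.

\end{document}
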